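\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\IC}{IC}

\begin{document}
\title{On deformations of higher rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $k$-rational singularities are preserved by small deformations, with no
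complete intersection hypothesis. We also show that the same statement for $k$-Du Bois
singularities is false for every $k\geq 1$. Both notions are taken in the sense of Shen,
Venkatesh and Vo.
\end{abstract}

\maketitle

\section{Introduction}

We extend Elkik's theorem on rational singularities to $k$-rational singularities, whose
definition is recalled in \eqref{d_higher}.

\begin{theorem}\label{t_main}
Let $\pi\colon X\lra B$ be a flat morphism of schemes of finite type over $\CC$, and let
$k\geq 0$ be an integer.

Then the set of closed points of $X$ at which the fibre of $\pi$ has $k$-rational
singularities is open.
\end{theorem}

The proof also gives inversion of adjunction, and the invariance of some Hodge numbers.

\begin{corollary}\label{c_inversion}
Let $S$ be an effective Cartier divisor on a variety $X$.

If $S$ has $k$-rational singularities, then so does $X$, in a neighbourhood of $S$.
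\end{corollary}

\begin{corollary}\label{c_hodge}
Let $\pi\colon X\lra B$ be a flat proper morphism of schemes of finite type over $\CC$,
where $B$ is connected. Suppose that every closed fibre $X_b$ has $k$-rational
singularities.

Then for $p\leq k$ and every $q$, the number
$$
h^q(X_b,\Omega^{[p]}_{X_b})=\dim \gr^p_F H^{p+q}(X_b,\CC)
$$
is independent of $b$.
\end{corollary}

Higher Du Bois singularities behave differently.

\begin{theorem}\label{t_dubois}
For every $k\geq 1$ there is a flat family of normal affine varieties over $\mathbb{A}^1$,
whose central fibre is toric and $k$-Du Bois, and whose other fibres are not even
pre-$1$-Du Bois.
\end{theorem}

Rational and Du Bois singularities are the ones for which the structure sheaf plays the
same role in Hodge theory as it does on a smooth variety. Their usefulness in the study of
moduli rests on the fact that they deform. This is due to Elkik \cite{Elkik} in the
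rational case, and to Kov\'acs and Schwede \cite{KoS} in the Du Bois case.

If we ask for the same behaviour from $p$-forms, for all $p\leq k$, then we arrive at
$k$-rational and $k$-Du Bois singularities. These were first studied for hypersurfaces and
local complete intersections, see \cite{MOPW}, \cite{JKSY}, \cite{FL} and \cite{MP}. The
original definitions use K\"ahler differentials. Away from complete intersections they are
very restrictive, and exclude even simple quotient singularities. Shen, Venkatesh and Vo
\cite{SVV} gave definitions which agree with the original ones for local complete
intersections, and which allow quotient singularities and many cones. The first thing one
would like to know about them is the following.

\begin{question}\label{q_deform}
Is a small deformation of a $k$-rational singularity $k$-rational? Is a small deformation
of a $k$-Du Bois singularity $k$-Du Bois?
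\end{question}

For local complete intersections the answer to both parts is yes. In this case both
properties are detected by the minimal exponent, which is lower semicontinuous. For
hypersurfaces see \cite{MP20}, \cite{MOPW}, \cite{JKSY} and \cite{MP}, and in general see
the work of Chen, Dirks, Musta\c{t}\u{a} and Olano, \cite{CDMO} and \cite{CDM}. In the
same setting Chen \cite{Chen} proved inversion of adjunction, and Friedman and Laza
\cite{FL} proved that the Hodge numbers in \eqref{c_hodge} are constant, assuming only
that the fibres are $k$-Du Bois. We are not aware of an earlier answer to
\eqref{q_deform} for arbitrary varieties, when $k\geq 1$. Together, \eqref{t_main} and
\eqref{t_dubois} answer both parts for every $k$.

The difficulty is as follows. If $S\subset X$ is a Cartier divisor, then $\OO_X$ restricts
to $\OO_S$, and the proofs for $k=0$ start from there. On the other hand a reflexive form
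on $S$ need not lift to $X$, even locally. This is what goes wrong in \eqref{t_dubois}.
So we prove that forms lift at the same time as we prove that $X$ is $k$-rational, by
induction on the dimension. The precise statement is stronger than \eqref{c_inversion},
since $k$-rational singularities occur in codimension at least $2k+2$.

\begin{theorem}\label{t_lift}
Let $S$ be an effective Cartier divisor on a variety $X$. Assume that
\begin{enumerate}
\item $S$ is normal and pre-$k$-rational, and
\item the singular locus of $S$ has codimension at least $k+2$ in $S$.
\end{enumerate}

Then $X$ is normal and pre-$k$-rational in a neighbourhood of $S$, and the restriction map
$\Omega^{[p]}_X\lra\Omega^{[p]}_S$ is surjective for $p\leq k$.
\end{theorem}

Condition (2) cannot be dropped for any $k\geq 1$, and it is sharp for $k=1$, see
\eqref{l_sharp}. We do not know whether it is sharp for $k\geq 2$.

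We sketch the argument. Let $n=\dim X$, let $t$ be an equation of $S$, and let
$f\colon Y\lra X$ be a resolution, with exceptional divisor $E$. We must show that the
sheaves $R^if_*\Omega^p_Y(\log E)$ vanish for $i>0$. The difference between restricting
forms to $S$ and restricting them to its strict transform is measured by a complex
$Rf_*N^p$. By induction this complex is supported at a point. Steenbrink's vanishing
theorem, read as a bound on depth, then shows that it has no cohomology in degrees less
than $n-p-1$. It follows that multiplication by $t$ on $R^if_*\Omega^p_Y(\log E)$ is
surjective for $0<i<n-p-1$, and injective for $i=n-p-1$. Finally a local vanishing theorem,
see \S\ref{s_local}, shows that this sheaf has finite length for $i=n-p-1$, and is zero for
larger $i$.

The material of \S\ref{s_general} and \S\ref{s_local} is essentially known. The
behaviour of these singularities under general hyperplane sections is worked out in
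\cite{SVV}. Local vanishing for $1$-forms is due to Kebekus and Schnell \cite{KS}. For
$p$-forms it follows from the comparison of the Du Bois complex with the intersection
complex, due to Park and Popa \cite{PP}; see also Dirks, Olano and Raychaudhury \cite{DOR}
and Popa, Shen and Vo \cite{PSV}. We give proofs of the statements that we need. The
passage from \eqref{t_lift} to \eqref{c_hodge} uses the method of Du Bois and Jarraud
\cite{DJ}, as in \cite{FL}.

\section{Notation and conventions}

All schemes are of finite type over $\CC$, varieties are integral, and points are closed.
Our definitions and local statements apply to a normal scheme one component at a time.
If $X$ is normal then $\Omega^{[p]}_X$ denotes the reflexive hull of $\Omega^p_X$. Sheaves
of forms of negative degree are zero. We write $\HH^i$ for the cohomology of a complex, and
$H^i_x$ for local hypercohomology at a point $x$.

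Let $X$ be a variety of dimension $n$, with dualising complex $\omega_X^\bullet$. We denote
by $\DB^p_X$ the $p$th graded piece of the Du Bois complex \cite{DuBois}, shifted so that
it is $\Omega^p_X$ when $X$ is smooth. We put
$$
\KK^p_X=R\mathcal{H}om(\DB_X^{n-p},\omega_X^\bullet[-n]).
$$
The following definitions are from \cite{SVV}.

\begin{definition}\label{d_higher}
Let $X$ be a variety.
\begin{enumerate}
\item $X$ is \textbf{pre-$k$-rational} if $\HH^i(\KK^p_X)=0$ for $i>0$ and $p\leq k$.
\item $X$ is \textbf{$k$-rational} if it is normal and pre-$k$-rational, and $\Sing X$ has
codimension at least $2k+2$.
\item $X$ is \textbf{pre-$k$-Du Bois} if $\HH^i(\DB^p_X)=0$ for $i>0$ and $p\leq k$.
\item $X$ is \textbf{$k$-Du Bois} if it is seminormal and pre-$k$-Du Bois,
$\HH^0(\DB^p_X)$ is reflexive for $p\leq k$, and $\Sing X$ has codimension at least $2k+1$.
\end{enumerate}
\end{definition}

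Condition (1) is empty when $k=-1$.

Let $Z\subsetneq X$ be a closed subset which contains $\Sing X$. A \textit{resolution of
$(X,Z)$} is a projective birational morphism $f\colon Y\lra X$ from a smooth variety, which
is an isomorphism over $X\setminus Z$, such that $E=f^{-1}(Z)_{\mathrm{red}}$ is a divisor
with simple normal crossings. There is an exact triangle
$$
Rf_*\Omega^q_Y(\log E)(-E)\lra \DB^q_X\lra\DB^q_Z\overset{+1}{\lra},
$$
and $\DB^q_Z=0$ for $q>\dim Z$, see \cite{DuBois} and \cite{GNPP}. Taking $q=n-p$ and
applying Grothendieck duality, we get
$$
\KK^p_X\simeq Rf_*\Omega^p_Y(\log E)\qquad\text{for}\qquad p<\codim Z.
$$
We use this identification without further comment. In particular $0$-rational means
rational.

\begin{theorem}\label{t_known}
Let $X$ be a normal pre-$k$-rational variety, where $0\leq k<\codim\Sing X$.

Then $\DB^p_X$ and $\KK^p_X$ are both quasi-isomorphic to the sheaf $\Omega^{[p]}_X$, for
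$p\leq k$.
\end{theorem}
\begin{proof}
As $X$ has rational singularities, every reflexive form extends to a resolution, by
\cite{KS}. Hence $\HH^0(\KK^p_X)=\Omega_X^{[p]}$. For the same reason
$\HH^0(\DB^p_X)=\Omega^{[p]}_X$, by \cite{KS} and \cite{HJ}. Finally $X$ is pre-$k$-Du
Bois, by Theorem B of \cite{SVV}.
\end{proof}

\section{Generalities on logarithmic forms}\label{s_general}

We need a bound on depth, and a way to pass to a hyperplane section and back.

\begin{lemma}\label{l_depth}
Let $X$ be a variety of dimension $n$, let $f\colon Y\lra X$ be a resolution of $(X,Z)$,
and let $x$ be a point of $X$.

Then
$$
H^j_x(Rf_*\Omega^p_Y(\log E))=0\qquad\text{for}\qquad j+p<n.
$$
\end{lemma}
\begin{proof}
By Grothendieck duality and local duality, this group is the Matlis dual of the stalk at
$x$ of
$$
R^{n-j}f_*\Omega_Y^{n-p}(\log E)(-E).
$$
Steenbrink's theorem \cite{Steenbrink} says that $R^if_*\Omega^q_Y(\log E)(-E)=0$ whenever
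$i+q>n$.
\end{proof}

\begin{lemma}\label{l_cut}
Let $f\colon Y\lra X$ be a projective morphism, where $Y$ is smooth. Let $h$ be a regular
function on $X$, and let $H'$ be the divisor of $f^*h$. Suppose that $H'$ is smooth and
that $\Delta+H'$ is a reduced divisor with simple normal crossings. Put
$$
A^p=\Omega^p_Y(\log\Delta)\qquad\text{and}\qquad A^p_H=\Omega^p_{H'}(\log\Delta|_{H'}).
$$
\begin{enumerate}
\item If $R^if_*A^p=0$ for all $i>0$ and $p\leq k$, then $R^if_*A_H^p=0$ for all $i>0$ and
$p\leq k$.
\item Let $\mathcal{F}$ be a coherent sheaf on $Y$ on which $h$ acts injectively, and let
$x$ be a zero of $h$. Fix $i$ and $p$. If $R^if_*(A_H^q\otimes\mathcal{F})$ vanishes at $x$
for $q=p-1$ and $q=p$, then $R^if_*(A^p\otimes\mathcal{F})$ vanishes at $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
The normal bundle of $H'$ is trivial, so that there is an exact sequence of vector bundles
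on $H'$,
$$
0\lra A_H^{p-1}\lra A^p|_{H'}\lra A_H^p\lra 0.
$$
We also have the exact sequence
$$
0\lra A^p\otimes\mathcal{F}\overset{h}{\lra}A^p\otimes\mathcal{F}\lra
A^p|_{H'}\otimes\mathcal{F}\lra 0.
$$

In case (1), the second sequence with $\mathcal{F}=\OO_Y$ shows that $A^p|_{H'}$ has no
higher direct images. By the first sequence, $R^if_*A_H^p$ injects into
$R^{i+1}f_*A_H^{p-1}$ for $i>0$, and we conclude by induction on $p$.

In case (2), the first sequence remains exact after tensoring with $\mathcal{F}$, as it is
locally split. Thus $R^if_*(A^p|_{H'}\otimes\mathcal{F})$ vanishes at $x$. By the second
sequence, $h$ acts surjectively on the stalk of $R^if_*(A^p\otimes\mathcal{F})$ at $x$, and
this stalk is zero by Nakayama's lemma.
\end{proof}

Suppose that $X$ is a normal closed subvariety of affine space, and that $f$ is a
resolution of $(X,Z)$. By the theorems of Bertini and Seidenberg, a general hyperplane
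section $H$ is normal, and $H'=f^{-1}(H)$ is smooth and transverse to any given divisor with
simple normal crossings. Moreover $H'\lra H$ is a resolution of $(H,Z\cap H)$, and the
codimension of $Z\cap H$ in $H$ is at least that of $Z$ in $X$. Note also that $H$ meets
any given closed subset of $X$ of positive dimension.

\section{Local vanishing}\label{s_local}

This is the only section in which we use mixed Hodge modules directly.

\begin{theorem}\label{t_local}
Let $X$ be a normal pre-$(p-1)$-rational variety of dimension $n$, where $0\leq p<n$ and
$p<\codim\Sing X$.

Then $\HH^i(\KK^p_X)=0$ for $i\geq n-p$.
\end{theorem}

We first collect the facts that we need from \cite{Saito90} and \cite{Saito00}; see also
\cite{KS}. The question is local, so we may embed $X$ in a smooth variety, on which we use
right $\mathcal{D}$-modules. For a bounded complex $M$ of mixed Hodge modules on $X$, put
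$$
G^q(M)=\gr^F_{-q}\DR(M)\qquad\text{and}\qquad M^*=(\mathbb{D}M)(-n).
$$
A \textit{constituent} of $M$ is a simple subquotient of one of the modules $\HH^j(M)$.

\begin{enumerate}
\item[(a)] $G^q$ is an exact functor to the bounded derived category of coherent sheaves on
$X$, and
$$
G^q(M^*)\simeq R\mathcal{H}om(G^{n-q}(M),\omega_X^\bullet).
$$
\item[(b)] If $M$ is a single module, then $G^q(M)$ lies in degrees at most zero. If in
addition $F_{-q-1}M=0$, then $G^q(M)$ is the sheaf $F_{-q}M$, placed in degree zero.
Morphisms of mixed Hodge modules are strict for $F$.
\item[(c)] Let $Q=\QQ^H_X[n]$. Then $G^q(Q)\simeq\DB^q_X[n-q]$, and so
$G^q(Q^*)\simeq\KK^q_X[n-q]$.
\item[(d)] The module $\HH^j(Q)$ is zero for $j>0$, and has weights at most $n+j$. Moreover
$\gr^W_n\HH^0(Q)$ is the intersection complex $\IC$, and $\IC^*\simeq\IC$.
\end{enumerate}

Let $M$ be a simple Hodge module, whose support has dimension $d$. It is generically given
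by a rational variation of Hodge structure $\mathcal{V}$. Let $a(M)$ and $b(M)$ be the
least and the greatest $q$ such that $\gr_F^q\mathcal{V}\neq 0$. By Hodge symmetry, $M$ has
weight $a(M)+b(M)+d$.

\begin{lemma}\label{l_simple}
Let $M$ be a simple Hodge module on $X$ of weight at most $n-1$, and put $a=a(M)$. Then
\begin{enumerate}
\item $G^q(M^*)=0$ for $q\leq a$, and
\item $F_{a-n-1}M^*=0$ and $F_{a-n}M^*\neq 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $b=b(M)$. Generically the first non-zero piece of the Hodge filtration of $M$ is
$F_{-b-d}M$. This is true everywhere, since $M$ has no non-zero sections supported on a
proper closed subset of its support. Thus $G^q(M)=0$ for $q>b+d$. By (a), $G^q(M^*)=0$
for $q<n-b-d$. As $a+b+d\leq n-1$, this gives (1).

The simple module $M^*$ is generically given by $\mathcal{V}^\vee(d-n)$. Hence
$b(M^*)+d=n-a$, and (2) follows from the first observation, applied to $M^*$.
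\end{proof}

\begin{proof}[Proof of \eqref{t_local}]
By (d) there are dual exact triangles
$$
R\lra Q\lra\IC\overset{+1}{\lra}\qquad\text{and}\qquad
\IC\lra Q^*\lra R^*\overset{+1}{\lra},
$$
where $R$ is supported on $\Sing X$, and every constituent of $R$ has weight at most $n-1$.

\begin{claim}\label{c_level}
$a(M)\geq p$ for every constituent $M$ of $R$.
\end{claim}
\begin{proof}[Proof of claim]
Let $a$ be the least value of $a(M)$, and suppose that $a<p$. By (1) of \eqref{l_simple},
$G^a(R^*)=0$. Thus the second map in
$$
G^a(Q)\lra G^a(\IC)\lra G^a(Q^*)
$$
is an isomorphism. So is the composition. Indeed, if $a<0$ then both ends are zero. If
$a\geq 0$ then by (c) and \eqref{t_known} it is a shift of a map of reflexive sheaves,
which is an isomorphism on the smooth locus. It follows that $G^a(R)=0$, and so
$G^{n-a}(R^*)=0$, by (a).

On the other hand, (2) of \eqref{l_simple} and strictness imply that $F_{a-n-1}\HH^j(R^*)=0$
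for every $j$, and that $F_{a-n}\HH^j(R^*)\neq 0$ for some $j$. By (b), each complex
$G^{n-a}(\HH^j(R^*))$ is concentrated in degree zero, so that
$$
\HH^j(G^{n-a}(R^*))=F_{a-n}\HH^j(R^*).
$$
This is a contradiction.
\end{proof}

By the claim and (1) of \eqref{l_simple}, $G^q(R^*)=0$ for $q\leq p$. Therefore
$$
G^q(\IC)\simeq\KK^q_X[n-q]\qquad\text{for}\qquad q\leq p.
$$
By (b), this proves the theorem for $i>n-p$.

It remains to show that $\HH^0(G^p(\IC))=0$. Consider the spectral sequence of the Hodge
filtration on the analytic de Rham complex of $\IC$. Its first page consists of the
analytifications of the sheaves $\HH^j(G^q(\IC))$. It converges to the cohomology sheaves
of the underlying perverse sheaf, and these vanish in degree zero, as $n>0$. The
differentials which leave $\HH^0(G^p(\IC))$ are zero by (b). Those which arrive there start
from subquotients of
$$
\HH^{-1}(G^q(\IC))=\HH^{n-q-1}(\KK_X^q),\qquad q<p.
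$$
These sheaves vanish, since $n-q-1>0$ and $X$ is pre-$(p-1)$-rational. So
$\HH^0(G^p(\IC))$ survives to the limit, and it must be zero.
\end{proof}

\begin{corollary}\label{c_local}
Let $X$ be a normal pre-$(p-1)$-rational variety of dimension $n$, and let
$f\colon Y\lra X$ be a resolution of $(X,Z)$. Suppose that $0\leq p\leq n-2$ and that
$p<\codim Z$.

Then $R^if_*\Omega^p_Y(\log E)$ is zero for $i\geq n-p$, and has finite support for
$i=n-p-1$.
\end{corollary}
\begin{proof}
The first statement is \eqref{t_local}. For the second, we may assume that $X$ is affine.
Let $H$ be a general hyperplane section, and use the notation of \eqref{l_cut}, with
$\Delta=E$. By (1) of \eqref{l_cut}, $H$ is pre-$(p-1)$-rational. In particular
$R^{n-p-1}f_*A_H^{p-1}=0$. By \eqref{t_local}, applied to $H$, we also have
$R^{n-p-1}f_*A_H^p=0$. By (2) of \eqref{l_cut}, the support of $R^{n-p-1}f_*A^p$ does not
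meet $H$, and so it is finite.
\end{proof}

\section{Lifting forms}\label{s_lift}

Throughout this section $X$ is a normal affine variety of dimension $n$, and $t$ is a
regular function whose zero scheme $S$ is a normal variety of dimension $n-1$. We are given
a closed subset $Z$, containing $\Sing X$ and $\Sing S$, such that
$$
\codim_XZ\geq k+2\qquad\text{and}\qquad\codim_S(Z\cap S)\geq k+2.
$$
Let $f\colon Y\lra X$ be a resolution of $(X,Z)$, such that $E+T$ has simple normal
crossings, where $T$ is the strict transform of $S$. Then $T\lra S$ is a resolution of
$(S,Z\cap S)$. Put
$$
A^p=\Omega^p_Y(\log E),\qquad L^p=\Omega^p_Y(\log(E+T)),\qquad
A_T^p=\Omega^p_T(\log E|_T).
$$

The kernel of the restriction map $A^p\lra A^p_T$ is $L^p(-T)$, see (2.3) of \cite{EV}. It
contains $tL^p$. We define
$$
Q^p=A^p/tL^p\qquad\text{and}\qquad N^p=L^p(-T)/tL^p.
$$
Together with the residue sequence, this gives three exact sequences,
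\begin{gather}
0\lra A^p\lra L^p\lra A_T^{p-1}\lra 0,\tag{i}\label{e_one}\\
0\lra L^p\overset{t}{\lra}A^p\lra Q^p\lra 0,\tag{ii}\label{e_two}\\
0\lra N^p\lra Q^p\lra A_T^p\lra 0.\tag{iii}\label{e_three}
\end{gather}
The composition $A^p\lra L^p\lra A^p$ is multiplication by $t$. Note that
$N^p=L^p\otimes N^0$, and that $N^0$ is a line bundle on the divisor $f^*S-T$, which lies
over $Z\cap S$.

\begin{theorem}\label{t_key}
Suppose that $S$ is pre-$k$-rational. Then in a neighbourhood of $S$, for every $p\leq k$,
\begin{enumerate}
\item $R^if_*A^p=0$ for $i>0$, and
\item $R^if_*N^p=0$ for $i\geq 0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The hypothesis says that $R^if_*A_T^p=0$ for $i>0$ and $p\leq k$. We use induction on $n$.
Let $W$ be the set of points of $S$ at which one of the sheaves in (1) or (2) has a non-zero
stalk. It is a closed subset of $Z\cap S$, and we have to show that it is empty.

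\begin{claim}\label{c_finite}
$W$ is finite.
\end{claim}
\begin{proof}[Proof of claim]
Suppose not. Then a general hyperplane section $H$ of $X$ contains a point $x$ of $W$. As
$Z\cap S$ has positive dimension, $S$ has dimension at least three, so that $H$ and
$S\cap H$ are normal varieties. Put $H'=f^{-1}(H)$. The variety $H$, the function $t|_H$,
the subset $Z\cap H$ and the morphism $H'\lra H$ satisfy the assumptions of this section.
By (1) of \eqref{l_cut}, applied to $T\lra S$, the divisor $S\cap H$ is pre-$k$-rational.
By induction, (1) and (2) hold for $H$ at $x$.

Now apply (2) of \eqref{l_cut} twice. If we take $\Delta=E$ and $\mathcal{F}=\OO_Y$, then we
get (1) at $x$. Next take $\Delta=E+T$ and $\mathcal{F}=N^0$. This is allowed, since $H'$
contains no component of $f^*S-T$. The restriction of $N^0$ to $H'$ is the corresponding
sheaf for $H$, and so we get (2) at $x$. This contradicts the choice of $x$.
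\end{proof}

Suppose that $x\in W$. From now on we write $R^i\mathcal{F}$ for the stalk of
$R^if_*\mathcal{F}$ at $x$, and $H^j_x(\mathcal{F})$ for $H^j_x(Rf_*\mathcal{F})$. We will
prove (1) and (2) at $x$, by induction on $p$. So we may assume that $X$ is
pre-$(p-1)$-rational near $x$. Put
$$
e=n-p-1.
$$
As $Z\cap S$ is not empty, we have $n-1\geq k+2$, and so $e\geq 2$.

We start with the cohomology of $N^p$ in low degrees. By \eqref{l_depth}, applied to $X$ and
to $S$,
\begin{align*}
H^j_x(A^p)=H^j_x(A_T^{p-1})&=0\qquad\text{for } j\leq e,\\
H^j_x(A_T^p)&=0\qquad\text{for } j<e.
\end{align*}
By \eqref{e_one}, $H^j_x(L^p)=0$ for $j\leq e$. By \eqref{e_two}, $H^j_x(Q^p)=0$ for $j<e$.
By \eqref{e_three}, $H^j_x(N^p)=0$ for $j<e$. But \eqref{c_finite} implies that near $x$ the
complex $Rf_*N^p$ is supported at $x$, so that $H^j_x(N^p)=R^jN^p$. Thus
\begin{equation}
R^jN^p=0\qquad\text{for } j<e.\tag{iv}\label{e_four}
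\end{equation}
Using \eqref{e_three} again, and the hypothesis on $S$, we get
\begin{equation}
R^jQ^p=0\qquad\text{for } 0<j<e.\tag{v}\label{e_five}
\end{equation}

Now factor multiplication by $t$ as
$$
R^iA^p\overset{\alpha}{\lra}R^iL^p\overset{\beta}{\lra}R^iA^p.
$$
By \eqref{e_one} and the hypothesis on $S$, the map $\alpha$ is surjective for $i\geq 1$, and
bijective for $i\geq 2$. There are three cases.

If $0<i<e$, then $\beta$ is surjective, by \eqref{e_two} and \eqref{e_five}. Hence $t$ acts
surjectively on $R^iA^p$, and $R^iA^p=0$ by Nakayama's lemma.

If $i=e$, then $R^{e-1}Q^p=0$ by \eqref{e_five}, because $e\geq 2$. Hence both $\alpha$ and
$\beta$ are injective, and $t$ acts injectively on $R^eA^p$. This module has finite length,
by \eqref{c_local}, and $t$ vanishes at $x$. Thus $R^eA^p=0$.

If $i>e$, then $R^iA^p=0$ by \eqref{c_local}.

This proves (1) at $x$. By \eqref{e_one} and \eqref{e_two} it follows that
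$R^iL^p=R^iQ^p=0$ for all $i>0$. By \eqref{e_three}, $R^jN^p=0$ for $j\geq 2$. The cases
$j=0$ and $j=1$ are covered by \eqref{e_four}. So (2) holds at $x$ as well.

Thus (1) and (2) hold at $x$ for all $p\leq k$, which contradicts $x\in W$.
\end{proof}

\begin{proof}[Proof of \eqref{t_lift}]
The statement is local near a point of $S$. We may therefore assume that $X$ is affine, and
that $S$ is irreducible and defined by a function $t$. A variety is normal along a normal
Cartier divisor, so we may assume that $X$ is normal. Since $S\cap\Sing X\subset\Sing S$, we
may also assume that
$$
\dim\Sing X\leq\dim\Sing S+1.
$$
Then $Z=\Sing X\cup\Sing S$ satisfies the assumptions of this section, and $X$ is
pre-$k$-rational near $S$, by (1) of \eqref{t_key}.

Let $p\leq k$. Near $S$ we have $R^1f_*L^p=0$, by \eqref{e_one}, and $R^1f_*N^p=0$. By
\eqref{e_two} and \eqref{e_three}, both maps
$$
f_*A^p\lra f_*Q^p\lra f_*A^p_T
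$$
are surjective. By \eqref{t_known}, their composition is the restriction map
$\Omega_X^{[p]}\lra\Omega_S^{[p]}$.
\end{proof}

\section{Du Bois versus rational}\label{s_examples}

Our examples start from the classical smoothing of the cone over a rational normal scroll,
see \cite{Pinkham}. We then make a ramified base change.

Fix $r\geq 1$. Let $M$ be the variety of matrices
$$
\begin{pmatrix}x_0&x_1&\dots&x_r\\ y_0&y_1&\dots&y_r\end{pmatrix}
$$
of rank at most one. It is the affine cone over the Segre embedding of
$P=\PP^1\times\PP^r$, and it is Cohen--Macaulay of dimension $r+2$. Let $U$ be the
complement of the vertex. Let $\mathcal{L}$ be the pullback of $\OO_P(1,0)$ to $U$, and let
$\gamma\in H^1(U,\Omega^1_U)$ be its first Chern class.

\begin{lemma}\label{l_gamma}
$\gamma\neq 0$.
\end{lemma}
\begin{proof}
$U\lra P$ is a $\mathbb{G}_m$-bundle. The invariant part of the direct image of
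$\Omega^1_U$ is an extension
$$
0\lra\Omega^1_P\lra\mathcal{E}\lra\OO_P\lra 0,
$$
whose class is $c_1(\OO_P(1,1))$, up to sign. So this class spans the kernel of
$H^1(P,\Omega^1_P)\lra H^1(U,\Omega^1_U)$, and $c_1(\OO_P(1,0))$ is not a multiple of it.
\end{proof}

\begin{proof}[Proof of \eqref{t_dubois}]
Take $r=2k$. Put $t=x_1-y_0$, and let $S\subset M$ be the zero scheme of $t$. If
$x_i=u_0v_i$ and $y_i=u_1v_i$, then $S$ is the cone over the smooth divisor $u_0v_1=u_1v_0$
in $P$. Thus $S$ is Cohen--Macaulay of dimension $2k+1$, with an isolated singularity, and
so it is normal. It is toric, as its equation in $M$ is a binomial.

Consider the flat family of divisors
$$
X_\tau=\{t=\tau s^2\}\subset M\times\mathbb{A}^1,\qquad \tau\in\CC,
$$
where $s$ is the coordinate on $\mathbb{A}^1$. The central fibre $X_0=S\times\mathbb{A}^1$
is a normal toric variety, whose singular locus has codimension $2k+1$. On a normal toric
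variety $\DB^p\simeq\Omega^{[p]}$ for all $p$, see Chapter V of \cite{GNPP}. Hence $X_0$ is
$k$-Du Bois.

The other fibres are all isomorphic to $X=X_1$. This is a double cover of $M$. Let
$\nu\colon V\lra U$ be its restriction over $U$. It is branched along the smooth divisor
$D=S\cap U$, so that $V$ is smooth. Thus $X$ is Cohen--Macaulay and smooth outside the
origin, and so it is normal. Let $f\colon Y\lra X$ be a resolution of $(X,\{0\})$. Then
$$
H^0(X,\HH^1(\DB^1_X))=H^1(Y,\Omega^1_Y(\log E)(-E)).
$$
The line bundle $\nu^*\mathcal{L}$ extends to $Y$, so that $\nu^*\gamma$ is the restriction
of a class in $H^1(Y,\Omega^1_Y)$. Since $s$ vanishes along $E$, the class
$$
s\,\nu^*\gamma\in H^1(V,\Omega^1_V)
$$
is the restriction of a class in $H^1(Y,\Omega^1_Y(\log E)(-E))$. To show that $X$ is not
pre-$1$-Du Bois, it is therefore enough to check that $s\,\nu^*\gamma\neq 0$.

As $2\,ds=s\,dt/t$, the anti-invariant summand of $\nu_*\Omega^1_V$ is
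$s\cdot\Omega^1_U(\log D)$. So we need the image of $\gamma$ in $H^1(U,\Omega^1_U(\log D))$
to be non-zero. Every regular function on $D$ extends to $S$, by normality, and then lifts
to a function $g$ on $M$. It is the residue of $g\,dt/t$. The residue sequence now shows
that
$$
H^1(U,\Omega^1_U)\lra H^1(U,\Omega^1_U(\log D))
$$
is injective, and we conclude by \eqref{l_gamma}.
\end{proof}

The same class shows that we need a bound on the singular locus in \eqref{t_lift}.

\begin{lemma}\label{l_sharp}
There is a normal Cartier divisor $S\subset X$, which is pre-$k$-rational for every $k$,
such that no neighbourhood of $S$ in $X$ is pre-$1$-rational.
\end{lemma}
\begin{proof}
Let $X\subset\mathbb{A}^5$ be the hypersurface
$$
w^2=xyz+t(x^2+y^2+z^2),
$$
and let $S$ be given by $t=0$. Then $S=\CC^3/(\mathbb{Z}/2)^2$, and quotient singularities
are pre-$k$-rational for every $k$, see \cite{SVV}. Every other fibre of $t$ has an
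ordinary double point at $x=y=z=w=0$. Analytically this is the vertex of $M$, for $r=1$.
The class $\gamma$ extends to a resolution of $M$, and so \eqref{l_gamma} implies that $M$
is not pre-$1$-rational. On the other hand, if a neighbourhood of $S$ were pre-$1$-rational,
then so would be its intersection with a general fibre, by (1) of \eqref{l_cut}.
\end{proof}

\section{Families}

We prove a slightly more general form of \eqref{t_main}.

\begin{theorem}\label{t_open}
Let $\pi\colon X\lra B$ be a flat morphism, and fix an integer $c\geq k+2$. Let $X^\circ$
be the set of points near which the fibre of $\pi$ is normal and pre-$k$-rational, and has
singular locus of codimension at least $c$.

Then $X^\circ$ is open.
\end{theorem}
\begin{proof}
Let $Z$ be the locus where $\pi$ is not smooth. The locus where the fibres are normal is
open, and on it their dimension is locally constant. The dimension of the fibres of $Z$ is
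upper semicontinuous. So we may assume that every fibre $X_b$ is normal, and that $Z_b$ has
codimension at least $c$ in $X_b$.

We first check that $X^\circ$ is constructible. By Noetherian induction we may assume that
$B$ is a smooth variety, and we are free to shrink it. Then $X$ is normal. Let
$f\colon Y\lra X$ be a resolution of $(X,Z)$. After shrinking $B$, both $Y$ and all strata
of $E$ are smooth over $B$, and all of the sheaves
$$
R^if_*\Omega^p_{Y/B}(\log E)
$$
are flat over $B$. Then $Y_b\lra X_b$ is a resolution of $(X_b,Z_b)$, and these sheaves
restrict to the corresponding sheaves on $X_b$. Hence $X^\circ$ is the complement of the
union of their supports, for $i>0$ and $p\leq k$.

Now suppose that $X^\circ$ is not open. As it is constructible, there is a smooth pointed
curve $(C,0)$ and a morphism $C\lra X$, which sends $0$ into $X^\circ$ and every other point
into its complement. After base change we may assume that $B=C$, and that $\pi$ has a
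section $\sigma$ such that $\sigma(b)\in X^\circ$ exactly when $b=0$.

By \eqref{t_lift} there is a normal pre-$k$-rational neighbourhood $V$ of $\sigma(0)$.
Choose a resolution of $(V,Z\cap V)$. By generic smoothness, for general $b\in C$ we may
apply (1) of \eqref{l_cut} to a local equation of $V_b$. Thus $V_b$ is pre-$k$-rational.
Since $V_b$ contains $\sigma(b)$, this is a contradiction.
\end{proof}

\begin{lemma}\label{l_base}
Let $\pi\colon X\lra B$ be a flat morphism to a smooth curve, whose fibres are
$k$-rational. Let $\Omega^{[p]}_{X/B}$ be the reflexive hull of $\Omega^p_{X/B}$.

Then for $p\leq k$ this sheaf is flat over $B$, and its restriction to any fibre $S$ is
$\Omega^{[p]}_S$.
\end{lemma}
\begin{proof}
The sheaf is flat because it is torsion free. As it is reflexive and $X$ is normal, its
restriction to the Cartier divisor $S$ is torsion free. So the natural map
$$
\Omega^{[p]}_{X/B}|_S\lra\Omega^{[p]}_S,
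$$
which is an isomorphism on the smooth locus of $S$, is injective. It is surjective, since
the surjection $\Omega_X^{[p]}\lra\Omega_S^{[p]}$ of \eqref{t_lift} factors through it.
\end{proof}

\begin{proof}[Proof of \eqref{t_main}]
Take $c=2k+2$ in \eqref{t_open}.
\end{proof}

\begin{proof}[Proof of \eqref{c_inversion}]
Near $S$, the variety $X$ is normal and pre-$k$-rational by \eqref{t_lift}. Its singular
locus has codimension at least $2k+2$ there, because $S\cap\Sing X\subset\Sing S$.
\end{proof}

\begin{proof}[Proof of \eqref{c_hodge}]
Let $S$ be a fibre. The Hodge to de Rham spectral sequence of the Du Bois complex of $S$
degenerates \cite{DuBois}, so the two numbers in the statement agree, by \eqref{t_known}.
More precisely, the sheaves $\HH^0(\DB^j_S)$ form a complex, which maps to the Du Bois
complex, compatibly with the filtrations. For $p\leq k$ it follows that
$$
\mathbb{H}^i(S,\OO_S\to\Omega^{[1]}_S\to\dots\to\Omega_S^{[p]})=H^i(S,\CC)/F^{p+1}.
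$$
It is enough to show that the dimension of this space does not depend on the fibre, for
every $i$ and every $p\leq k$.

Any two points of $B$ are joined by a chain of curves, so we may assume that $B$ is a
smooth curve. Let $C^\bullet$ be the complex
$$
\OO_X\lra\Omega^{[1]}_{X/B}\lra\dots\lra\Omega^{[p]}_{X/B}.
$$
Its differentials are linear over $\OO_B$. By \eqref{l_base}, its terms are flat over $B$,
and it restricts to the complex above on every fibre. Thus $R\pi_*C^\bullet$ is a perfect
complex, whose formation commutes with base change.

Fix $b\in B$, with fibre $S$, and let $A$ be a non-zero Artinian quotient of $\OO_{B,b}$. In
the analytic topology, the constant sheaf $A$ on $S$ maps to $C^\bullet\otimes A$. The
composition
$$
H^i(S,A)\lra\mathbb{H}^i(S,C^\bullet\otimes A)\lra\mathbb{H}^i(S,C^\bullet|_S)
=H^i(S,\CC)/F^{p+1}
$$
is surjective, and so the second map is surjective. Represent $R\pi_*C^\bullet$ near $b$ by
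a bounded complex of finite free modules whose differentials vanish at $b$. Surjectivity
for all $i$, and Nakayama's lemma, imply that the differentials vanish after tensoring with
$A$. As $A$ is arbitrary, they are zero. Hence the dimension of $H^i(X_{b'},\CC)/F^{p+1}$
is constant for $b'$ near $b$.
\end{proof}

\end{document}
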